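\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainth}{Theorem}
\newtheorem*{theoNoNum}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CA}{\mathcal A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The optimal modulus of continuity in the Liv\v{s}ic theorem for matrix cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kalinin proved that a H\"older matrix cocycle over a hyperbolic system is a coboundary as soon as its products along periodic orbits are trivial. We determine how far the H\"older condition can be relaxed. For a modulus of continuity $\omega(r)=O(|\log r|^{-2})$, the statement holds for all $\omega$-continuous cocycles if and only if
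$$\int_1^\infty\frac{1}{t^2}\log\frac{1}{\omega(e^{-t})}\,dt=+\infty .$$
Thus the theorem extends beyond H\"older cocycles but, in contrast with the commutative case, it is false for Dini cocycles. Whenever the integral is finite, we construct an $\omega$-continuous $\SL_2(\R)$ cocycle with trivial periodic products and a positive Lyapunov exponent. The construction cuts orbits into maximal words, as does the method of accidents used by B\'edaride, Cassaigne, Hubert and Leplaideur for the Thue-Morse subshift.
\end{abstract}

\section{Introduction}

Given a dynamical system $(X,f)$ and a continuous map $A:X\to\GL_d(\R)$, the associated cocycle is the family of products
$$A_n(x):=A(f^{n-1}x)\cdots A(fx)A(x).$$
It is a coboundary if $A(x)=P(fx)P(x)^{-1}$ for some continuous $P:X\to\GL_d(\R)$. A coboundary has trivial periodic data: $A_n(p)=I$ whenever $f^np=p$. A Liv\v{s}ic theorem asserts the converse. For hyperbolic systems, Liv\v{s}ic \cite{Liv71,Liv72} proved it for H\"older cocycles which are real valued, or close enough to the identity. His argument for real valued cocycles only needs the Dini condition $\int_0^1\omega(r)\,dr/r<\infty$ on the modulus of continuity $\omega$.

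For matrices, the difficulty is that an error committed at one place is amplified by the products on both sides of it. The problem stayed open for almost forty years, until Kalinin \cite{Kal11} solved it for all H\"older cocycles. His main step is that the Lyapunov exponents of any ergodic measure are approximated by those of periodic orbits. The H\"older condition is used to beat a subexponential amplification of the errors. Bochi \cite{Boc-iso} later showed that this approximation can fail for a cocycle which is merely continuous.

This leaves the question of the regularity that the Liv\v{s}ic theorem really needs. Is the Dini condition enough, as it is for $d=1$? Or is the H\"older condition necessary? To our knowledge both questions were open. We show that both answers are negative and we locate the threshold. Precise statements are given in Section~\ref{sec-results}. In short:

\begin{theoNoNum}
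Let $f$ be a transitive Anosov diffeomorphism, or a two-sided full shift on at least two symbols. Let $d\ge2$, and let $\omega(r)=O(|\log r|^{-2})$ be a modulus of continuity. The Liv\v{s}ic theorem holds for all $\omega$-continuous maps $A:X\to\GL_d(\R)$ if and only if
$$\int_1^\infty\frac{1}{t^2}\log\frac{1}{\omega(e^{-t})}\,dt=+\infty .$$
\end{theoNoNum}

For instance, if $\omega(r)=r^{1/(\log|\log r|)^{\beta}}$ near $0$, the theorem holds for $\beta\le1$ and fails for $\beta>1$. The integral is the logarithmic integral from the theory of quasi-analytic classes, see \cite{Koo88}. When it is finite, our examples also contradict the periodic approximation of Lyapunov exponents. When it is infinite, we do not know whether that approximation holds.

One step of the counterexample has a counterpart in thermodynamic formalism. To prove a freezing phase transition on the Thue-Morse subshift, B\'edaride, Cassaigne, Hubert and Leplaideur \cite{BCHL} cut an arbitrary sequence into maximal words of the language. The cuts are the \emph{accidents}, a notion going back to Bruin and Leplaideur \cite{BL13}. Their potential is chosen so that its Birkhoff sum telescopes between two accidents, and what remains is a convergent sum over the generations of the substitution. We borrow the cutting into maximal words and the term accident, and make the matrix product between two accidents collapse to the identity. A periodic orbit is entirely cut by accidents, so its product is trivial. An orbit without accidents sees exponential growth. The logarithmic integral is the sum over the generations.

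\medskip
{\bf Related works.}
Liv\v{s}ic theorems for non-commutative groups, under hypotheses which limit the distortion, are due to Parry \cite{Par99} and Schmidt \cite{Sch99}, among others. Grabarnik and Guysinsky \cite{GG17} extended Kalinin's theorem to H\"older cocycles with values in a Banach ring; see also \cite{KS19}. Our positive result holds in Banach algebras too, and its proof uses no ergodic theorem.

The closest earlier example is Bochi's \cite{Boc-iso}. It is a continuous cocycle over an expanding map, for which one ergodic measure has exponents away from zero while all the others have small exponents. Our construction borrows three further ideas. Cocycles with non-uniform growth over subshifts of Morse type go back to Walters \cite{Wal86}. Cancelling growth by exchanging the expanded and contracted directions is the method of Ma\~n\'e and Bochi \cite{Boc02}. Performing this exchange with tiny shears, amplified by long diagonal products, is an idea of Bocker and Viana \cite{BV17}. Recently Jiang, Li and Sun \cite{JLS26} used accidents for another question about Dini regularity, showing that typical periodic optimization can fail for real valued Dini potentials.

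\subsection{Background}

A \emph{modulus of continuity} is a non-decreasing function $\omega:(0,\infty)\to(0,\infty)$ tending to $0$ at $0$. A map $A$ from a metric space to a normed space is \emph{$\omega$-continuous} if $\|A(x)-A(y)\|\le H\omega(\dist(x,y))$ for some constant $H$ and all $x\ne y$. We set
$$J(\omega)=\int_1^\infty\frac{1}{t^2}\log^+\frac{1}{\omega(e^{-t})}\,dt,\qquad \wt\omega(r)=\int_0^r\frac{\omega(u)}{u}\,du .$$
The modulus $\omega$ is \emph{Dini} if $\wt\omega$ is finite. Then $\wt\omega$ is again a modulus of continuity.

\begin{definition}
A \emph{hyperbolic system} $(X,f)$ is one of the following:
\begin{itemize}
\item an infinite irreducible two-sided subshift of finite type, with the distance $\dist(x,y)=2^{-\min\{|i|:\,x_i\ne y_i\}}$;
\item the restriction of a $C^1$ diffeomorphism to an infinite, compact, transitive, locally maximal hyperbolic set, with the Riemannian distance.
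\end{itemize}
\end{definition}

In both cases $f$ is bi-Lipschitz and some point has a dense forward orbit. Matrices carry the Euclidean operator norm. The top Lyapunov exponent of an ergodic measure $\mu$ is the $\mu$-almost sure limit of $\frac1n\log\|A_n(x)\|$. A Banach algebra always has a unit $I$ of norm $1$. A cocycle is \emph{bounded} if $\sup_{n,x}\|A_n(x)^{\pm1}\|<\infty$. Every coboundary is bounded.

\subsection{Main results}\label{sec-results}

\begin{mainth}\label{thm-counter}
Let $(X,f)$ be a hyperbolic system and let $\omega$ be a modulus of continuity with $J(\omega)<\infty$. There exists an $\omega$-continuous map $A:X\to\SL_2(\R)$ with trivial periodic data, such that some ergodic measure has a positive Lyapunov exponent. In particular $A$ is not a coboundary.
\end{mainth}

\begin{mainth}\label{thm-livsic}
Let $(X,f)$ be a hyperbolic system and let $\omega$ be a Dini modulus with $J(\wt\omega)=\infty$. Let $A$ be an $\omega$-continuous map from $X$ to the group $G$ of invertible elements of a Banach algebra.
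\begin{enumerate}
\item If $\|A_n(p)^{\pm1}\|\le M$ for some constant $M$, whenever $f^np=p$, then the cocycle is bounded.
\item If the periodic data are trivial, then $A(x)=P(fx)P(x)^{-1}$ for a continuous map $P:X\to G$.
\end{enumerate}
\end{mainth}

\begin{corollary}
Let $(X,f)$ be a hyperbolic system and $d\ge2$. Let $\omega$ be a modulus with $\omega(r)=O(|\log r|^{-1-\varepsilon})$ as $r\to0$, for some $\varepsilon>0$. Every $\omega$-continuous map $X\to\GL_d(\R)$ with trivial periodic data is a coboundary if and only if $J(\omega)=\infty$.
\end{corollary}

\begin{proof}
If $J(\omega)<\infty$, take the direct sum of the cocycle of Theorem~\ref{thm-counter} with an identity matrix. Conversely, put $\delta=\varepsilon/(2+2\varepsilon)$. For $t\ge1$,
$$\wt\omega(e^{-t})=\int_t^\infty\omega(e^{-u})\,du\le\omega(e^{-t})^{\delta}\int_1^\infty\omega(e^{-u})^{1-\delta}du .$$
The last integrand is $O(u^{-1-\varepsilon/2})$. Hence $J(\omega)=\infty$ implies $J(\wt\omega)=\infty$, and Theorem~\ref{thm-livsic} applies.
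\end{proof}

The hypothesis on $\omega$ is mild. If instead $\omega(r)\ge c|\log r|^{-2}$ near $0$, then $J(\omega)<\infty$ and Theorem~\ref{thm-counter} applies. Only some moduli which oscillate between these two regimes are left undecided.

\section{More definitions and tools}

\subsection{Words and blocks}

We use the five-letter alphabet $\CA=\{0,1,\bullet,\langle,\rangle\}$. The letters $0$ and $1$ are the \emph{digits}, $\bullet$ is the \emph{slot}, and the last two are the \emph{brackets}. A word $w$ of length $|w|$ is written $w_0\dots w_{|w|-1}$. Let $(j_k)_{k\ge0}$ be integers with $0\le j_k\le k$. They will be chosen in Section~\ref{sec-choice}.

\begin{definition}\label{def-blocks}
Set $W_0^+=0$, $W_0^-=1$ and, for $k\ge0$,
\begin{align*}
F_k&=\langle\; W_k^-\bullet W_k^+\;\;W_k^+\bullet W_k^-\;\;W_k^-\bullet W_k^+\;\rangle,\\
W_{k+1}^\pm&=\langle\; F_{j_k}\,W_k^\pm\,F_{j_k}\,W_k^\pm\,W_k^\pm\,F_{j_k}\,W_k^\pm\,F_{j_k}\;\rangle .
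\end{align*}
These words, together with the two digits, are the \emph{blocks}. The blocks $F_k$ and $W^\pm_{k+1}$ are of \emph{generation} $k$. The occurrences of blocks displayed on a right-hand side are the \emph{children} of the block on the left. Digits have no children. The \emph{descendants} of a block are its children, their children, and so on.
\end{definition}

\begin{lemma}\label{lem-brackets}
The words $F_k$, $W_k^\pm$ are pairwise distinct, and none is a proper prefix of another. If the letter at position $i$ of a block $B$ is a digit or an opening bracket, then $B$ or one of its descendants begins at position $i$.
\end{lemma}

\begin{proof}
By induction, a block which is not a digit has balanced brackets, and its first letter is a bracket which is closed by its last letter. This gives the statement on prefixes. The $F_k$ are the only blocks with a slot enclosed by a single pair of brackets. In each family the lengths increase with $k$, and $W_k^+\ne W_k^-$ by induction. So the words are distinct. The last statement is also an induction: apart from its first letter, all the digits and opening brackets of a block lie in its children.
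\end{proof}

\subsection{Background on hyperbolic systems}

The next lemma collects classical facts, for which we refer to \cite{Bow75,KH95}.

\begin{lemma}\label{lem-hyp}
Let $(X,f)$ be a hyperbolic system. There are constants $C_0,\gamma,\delta_0>0$ and $c\in\N$ such that the following hold.
\begin{itemize}
\item[\rm(H1)] For all $x\in X$ and $N\ge1$, there are $p\in X$ and $q\in[N,N+c]$ with $f^qp=p$ and $\dist(f^jx,f^jp)\le C_0e^{-\gamma\min(j,N-j)}$ for $0\le j\le N$.
\item[\rm(H2)] If $r=\dist(x,f^Nx)\le\delta_0$, there is $p\in X$ with $f^Np=p$ and $\dist(f^jx,f^jp)\le C_0\,r\,e^{-\gamma\min(j,N-j)}$ for $0\le j\le N$.
\item[\rm(H3)] There are $m\ge1$ and disjoint compact sets $Q_a$, $a\in\CA$, whose union $Q$ satisfies $Q\cap f^iQ=\emptyset$ for $0<i<m$, and such that for every $\xi\in\CA^\Z$ some point $z$ satisfies $f^{mi}z\in Q_{\xi_i}$ for all $i\in\Z$.
\end{itemize}
\end{lemma}

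\begin{proof}
In an irreducible graph, any path can be completed to a loop by adding a bounded number of edges. This gives (H1) for subshifts. A transitive locally maximal hyperbolic set is a H\"older factor of an irreducible subshift of finite type \cite{Bow75}, so (H1) holds in general. Property (H2) is the Anosov closing lemma \cite[Section 6.4]{KH95}.

By the Birkhoff-Smale theorem and local maximality, $X$ contains a subsystem conjugate to an infinite irreducible subshift of finite type. So it is enough to prove (H3) for the edge shift of an irreducible graph which is not a cycle. Such a graph has a vertex with two distinct first return loops $\alpha$ and $\beta$. Identify $\CA$ with $\{1,\dots,5\}$ and put $w^{(a)}=\alpha^6\beta\alpha^a\beta\alpha^{6-a}\beta$. These five loops have the same length $m$. In a concatenation of them, six consecutive loops $\alpha$ occur only at the beginning of a $w^{(a)}$. Take for $Q_a$ the set of bi-infinite concatenations in which $w^{(a)}$ starts at position $0$.
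\end{proof}

\subsection{Accidents}

We fix $m$ and the sets $Q_a$ as in (H3). Choose $\epsilon>0$ so small that the closed $\epsilon$-neighbourhoods $V_a$ of the $Q_a$ are disjoint, and that their union $V$ satisfies $V\cap f^iV=\emptyset$ for $0<i<m$. Since $X$ may be connected, we need a continuous way to say that an orbit spells a block. Put
$$\chi_a(x)=\max\big(0,\,1-\dist(x,Q_a)/\epsilon\big).$$
For $\ell\ge1$, let $h_\ell:[0,1]\to[0,1]$ be equal to $0$ on $[0,1-\frac1\ell]$, equal to $1$ on $[1-\frac1{\ell+1},1]$, and affine in between. For a block $B$, define
\begin{equation}\label{eq-sB}
s_B(x)=h_{|B|}\Big(\min_{0\le i<|B|}\chi_{B_i}(f^{mi}x)\Big).
\end{equation}

\begin{definition}
Let $B$ be a block and $t\in\Z$. The pair $(B,t)$ is \emph{active} for $x$ if $s_B(f^tx)>0$. The number $s_B(f^tx)$ is its \emph{weight}, and the integer interval $[t,t+m(|B|-1)]$ is its \emph{span}. If $B'$ is a descendant of $B$ beginning at position $i$, then $(B',t+mi)$ is called a descendant of $(B,t)$. An active pair is \emph{maximal} if it is not a descendant of another active pair. In that case we say that $t$ is an \emph{accident} of $x$.
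\end{definition}

During the span of an active pair $(B,t)$, the orbit of $x$ lies in $V_{B_i}$ at time $t+mi$. It is outside $V$ at all other times of the span, because two visits to $V$ are at least $m$ apart. In \cite{BCHL} consecutive maximal words overlap in a bispecial word. Here the brackets rule out overlaps.

\begin{lemma}\label{lem-nested}
Let $x\in X$.
\begin{enumerate}
\item Every descendant of an active pair is active, with weight $1$.
\item If the spans of two distinct active pairs meet, then one pair is a descendant of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(B',t')$ be a descendant of an active pair $(B,t)$. The minimum in \eqref{eq-sB} for $(B',t')$ is at least the one for $(B,t)$. The latter exceeds $1-\frac1{|B|}\ge1-\frac1{|B'|+1}$. This proves the first point.

Let $(B,t)$ and $(B',t')$ be active, with intersecting spans and $t\le t'$. The time $t'$ is a visit to $V$ in the span of $(B,t)$. So $t'=t+mi$, and the words $B'$ and $B_iB_{i+1}\dots$ agree on their common length. In particular $B_i$ is a digit or an opening bracket. By Lemma~\ref{lem-brackets}, a block $B''$, which is $B$ or a descendant of $B$, begins at position $i$. One of $B'$, $B''$ is a prefix of the other, hence $B'=B''$.
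\end{proof}

\section{Main tool of the proof of Theorem \ref{thm-counter}}

\subsection{Scheme of the proof}

Until the end of Section~\ref{sec-proof} we assume $J(\omega)<\infty$. After multiplying $\omega$ by a constant, we may assume $\omega(1)\le1$. Then
$$\psi(t):=\log\frac1{\omega(e^{-t})},\qquad t\ge0,$$
is non-negative and non-decreasing, and $\int_1^\infty\psi(t)t^{-2}dt<\infty$. Since $\psi(t)/t\le\int_t^\infty\psi(u)u^{-2}du$, we have $\psi(t)=o(t)$.

We attach diagonal matrices to the letters, so that the product along $W_k^+$ has norm $2^{4^k}$ and the product along $F_k$ is the identity. An extremely small perturbation turns the product along $F_k$ into a rotation. With four such rotations, the product along $W_{k+1}^\pm$ can be cancelled exactly. The cocycle applies this cancellation on each maximal active pair. The perturbation is small enough for the modulus $\omega$ if $F_{j_k}$ has length of order $\psi(4^k)$. The exponential growth survives if the $F_{j_k}$ do not take too much room, that is, if $\sum_k\psi(4^k)4^{-k}<\infty$.

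\subsection{Decorations}

A \emph{decoration} of a word of length $\ell$ is a sequence $(M_0,\dots,M_{\ell-1})$ in $\SL_2(\R)$. Its \emph{product} is $M_{\ell-1}\cdots M_0$. The distance between two decorations is $\max_i\|M_i-M_i'\|$. Put $\Delta=\diag(2,1/2)$ and
$$E(0)=\Delta,\qquad E(1)=\Delta^{-1},\qquad E(\bullet)=E(\langle)=E(\rangle)=I .$$
The \emph{standard} decoration of $w$ is $(E(w_i))_i$. By induction, its product is $I$ for $F_k$ and $\Delta^{\pm4^k}$ for $W_k^\pm$.

The following statement is proved in Section~\ref{sec-tech}.

\begin{proposition}\label{prop-paths}
One can choose the integers $j_k$, positive numbers $\kappa_k$, and for each block $B$ a path of decorations $\Phi_B(s)$, $s\in[0,1]$, with the following properties.
\begin{enumerate}
\item The product of $\Phi_B(s)$ is $I$ for all $s$.
\item The decoration $\Phi_B(0)$ coincides with $\Phi_{B'}(1)$ on each child $B'$, and equals $I$ at the other positions.
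\item If $B$ is a digit, $\Phi_B$ is constant. If $B$ is of generation $k$, then $\Phi_B$ is $\kappa_k$-Lipschitz, and $\Phi_B(1)$ is at distance at most $\kappa_k$ from the standard decoration.
\item For every $K\ge1$ there is $C_K$ such that $\kappa_k\le C_K\,e^{-k-\psi(K4^k)}$ for all $k$.
\item There is $c_1$ such that $|W_k^\pm|\le c_14^k$ for all $k$.
\end{enumerate}
\end{proposition}

\subsection{Sum over the blocks}

We define the cocycle by
\begin{equation}\label{eq-def-A}
A(x)=I+\sum_BT_B(x),\qquad T_B(x)=\sum_{i=0}^{|B|-1}\Big[\Phi_B\big(s_B(f^{-mi}x)\big)_i-\Phi_B(0)_i\Big].
\end{equation}
The term of index $(B,i)$ vanishes unless $(B,-mi)$ is active for $x$. By Lemma~\ref{lem-nested}, this happens for at most one $i$ when $B$ is fixed. Hence
\begin{equation}\label{eq-sup}
\|T_B(x)\|\le\kappa_k\quad\text{if $B$ is of generation $k$,}
\end{equation}
and $T_B=0$ if $B$ is a digit. There are three blocks in each generation, so the series converges uniformly. It telescopes as follows.

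\begin{lemma}\label{lem-telescope}
If $x\notin V$, then $A(x)=I$. If $x\in V_a$, consider the active pairs whose span contains $0$.
\begin{enumerate}
\item If there is none, then $A(x)=I$.
\item If one of them, $(B,-mi)$, is maximal and has weight $s$, then $A(x)=\Phi_B(s)_i$.
\item If there are infinitely many, then $A(x)=E(a)$.
\end{enumerate}
In all cases $A(x)\in\SL_2(\R)$.
\end{lemma}

\begin{proof}
If $(B,-mi)$ is active and $0\le i<|B|$, then $x\in V_{B_i}$. So $A=I$ outside $V$. Let $x\in V_a$. The active pairs whose span contains $0$ are then all of this form, with $B_i=a$. By Lemma~\ref{lem-nested} they form a finite or infinite chain $(B^r,-mi_r)$, $r=0,1,\dots$, in which each pair is a child of the next one. All of them have weight $1$, except possibly the last. Moreover position $i_0$ lies in no child of $B^0$.

The second point of Proposition~\ref{prop-paths} gives
$$\Phi_{B^0}(0)_{i_0}=I,\qquad\Phi_{B^{r+1}}(0)_{i_{r+1}}=\Phi_{B^r}(1)_{i_r}.$$
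Therefore $I+T_{B^0}(x)+\dots+T_{B^r}(x)=\Phi_{B^r}(s_r)_{i_r}$, where $s_r$ is the weight of the $r$-th pair. This settles the case of a finite chain. If the chain is infinite, the generation of $B^r$ tends to infinity, and $\Phi_{B^r}(1)_{i_r}$ tends to $E(a)$ by the third point of Proposition~\ref{prop-paths}.
\end{proof}

\section{Technical lemmas}\label{sec-tech}

\subsection{Choice of the lengths}\label{sec-choice}

\begin{lemma}\label{lem-jk}
There are integers $0\le j_k\le k$ such that $\sum_k4^{j_k-k}<\infty$ and, for every $K\ge1$, one has $4^{j_k}\ge k+\psi(K4^k)$ for all large $k$.
\end{lemma}

\begin{proof}
For every $K\ge1$ the series $\sum_k\psi(K4^k)4^{-k}$ converges, because
$$\int_{K4^k}^{K4^{k+1}}\frac{\psi(t)}{t^2}\,dt\ge\frac{3}{4K}\,\psi(K4^k)4^{-k}.$$
Choose $k_1<k_2<\dots$ with $\sum_{k\ge k_r}\psi(r4^k)4^{-k}\le2^{-r}$. Put $K_k=r$ for $k_r\le k<k_{r+1}$, and $K_k=1$ for $k<k_1$. Then $K_k\to\infty$, and $y_k=1+k+\psi(K_k4^k)$ satisfies $\sum_ky_k4^{-k}<\infty$. Let $j_k=\min(k,\lceil\log_4y_k\rceil)$. We have $4^{j_k}\le4y_k$ for all $k$. For large $k$ we have $y_k\le4^k$, hence $4^{j_k}\ge y_k$.
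\end{proof}

We fix these integers and write $\ell_k=|W_k^\pm|$.

\begin{lemma}\label{lem-length}
The sequence $\ell_k4^{-k}$ is bounded.
\end{lemma}

\begin{proof}
We have $|F_k|=6\ell_k+5$ and $\ell_{k+1}=4\ell_k+24\ell_{j_k}+22$. So $x_k=\ell_k4^{-k}$ is non-decreasing, and $\ell_{k+1}\le4\ell_k+48\ell_{j_k}$. This gives $x_{k+1}\le x_k(1+12\cdot4^{j_k-k})$, and the infinite product converges by Lemma~\ref{lem-jk}.
\end{proof}

\subsection{Rotations}

We write
$$U(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad L(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad R_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.$$

\begin{lemma}\label{lem-rotation}
Let $\varepsilon_j=4^{-4^j}$. There is an $\varepsilon_j$-Lipschitz path of decorations $\Gamma_j(\theta)$ of $F_j$, defined for $|\theta|\le\pi/2$, such that $\Gamma_j(0)$ is standard and the product of $\Gamma_j(\theta)$ is $R_\theta$.
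\end{lemma}

\begin{proof}
Let $a=-\tan(\theta/2)$ and $b=\sin\theta$. Both are $1$-Lipschitz functions of $\theta$ on this interval. Start from the standard decoration and put $U(\varepsilon_ja)$, $L(\varepsilon_jb)$, $U(\varepsilon_ja)$ in the three slots displayed in Definition~\ref{def-blocks}. With $D=\Delta^{4^j}$ we have
$$D\,U(\varepsilon_ja)\,D^{-1}=U(a),\qquad D^{-1}L(\varepsilon_jb)\,D=L(b).$$
So the product is
$$U(a)L(b)U(a)=\begin{pmatrix}1+ab&a(2+ab)\\ b&1+ab\end{pmatrix}=R_\theta .\qedhere$$
\end{proof}

Let $\mathcal M$ be a decoration of $W_k^\pm$. We denote by $[\mathcal M,\theta]$ the following decoration of $W_{k+1}^\pm$. The four children $W_k^\pm$ carry $\mathcal M$. The four children $F_{j_k}$ carry, from left to right, $\Gamma_{j_k}(\theta)$, $\Gamma_{j_k}(-\theta)$, $\Gamma_{j_k}(\theta)$, $\Gamma_{j_k}(-\theta)$. The outer brackets carry $I$. If $\mathcal M$ has product $S$, then $[\mathcal M,\theta]$ has product
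$$\Pi(S,\theta):=S_\theta\,S^2\,S_\theta,\qquad\text{where }S_\theta=R_{-\theta}SR_\theta .$$

\begin{lemma}\label{lem-sym}
Let $S\in\SL_2(\R)$ be symmetric. Then $\Pi(S,\theta)$ is symmetric, and $\Pi(S^{-1},\theta)=\Pi(S,\theta)^{-1}$. Moreover $\Pi(S,\theta)=I$ if $S=I$ or if $\theta=\pi/2$.
\end{lemma}

\begin{proof}
The matrix $S_\theta$ is symmetric and $(S^{-1})_\theta=(S_\theta)^{-1}$. This gives the first two claims. If $S=\left(\begin{smallmatrix}u&v\\ v&w\end{smallmatrix}\right)$, then $S_{\pi/2}=\left(\begin{smallmatrix}w&-v\\-v&u\end{smallmatrix}\right)=S^{-1}$, which gives the last one.
\end{proof}

Put $\eta_0=2$ and $\eta_{k+1}=2\varepsilon_{j_k}$.

\begin{lemma}\label{lem-release}
For each $k\ge0$ there are $\eta_k$-Lipschitz paths of decorations $\rho_k^\pm(u)$ of $W_k^\pm$, $u\in[0,1]$, with the following properties. The decorations $\rho_k^\pm(0)$ are standard, and $\rho_k^\pm(1)$ have product $I$. For each $u$, the products of $\rho_k^+(u)$ and $\rho_k^-(u)$ are symmetric and inverse to each other.
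\end{lemma}

\begin{proof}
Take $\rho_0^\pm(u)=\Delta^{\pm(1-u)}$ and
\begin{equation}\label{eq-rho}
\rho_{k+1}^\pm(u)=[\rho_k^\pm(0),\,u\pi/2].
\end{equation}
The product of \eqref{eq-rho} is $\Pi(\Delta^{\pm4^k},u\pi/2)$. Lemmas~\ref{lem-rotation} and \ref{lem-sym} give all the claims.
\end{proof}

\subsection{Proof of Proposition \ref{prop-paths}}

Set $\kappa_k=2(\eta_k+\eta_{k+1})$ and define the paths as follows.
\begin{itemize}
\item If $B$ is a digit, $\Phi_B(s)=I$.
\item If $B=F_k$, each child $W_k^\pm$ carries $\rho_k^\pm(1-s)$, and the other positions carry $I$.
\item If $B=W_{k+1}^\pm$, then
$$\Phi_B(s)=\begin{cases}[\rho_k^\pm(1),\ \pi s]&\text{for }0\le s\le\frac12,\\[2pt] [\rho_k^\pm(2-2s),\ \pi/2]&\text{for }\frac12\le s\le1.\end{cases}$$
\end{itemize}

The product of $\Phi_{F_k}(s)$ is $I$, because the six children form three consecutive pairs with inverse products. The product of $\Phi_{W_{k+1}^\pm}(s)$ is $\Pi(S,\theta)$ with $S$ symmetric, and with $S=I$ or $\theta=\pi/2$. It equals $I$ by Lemma~\ref{lem-sym}. This is the first point.

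The decoration $\Phi_{F_k}(1)$ is standard, and $\Phi_{W_k^\pm}(1)=\rho_k^\pm(1)$ for all $k\ge0$, by \eqref{eq-rho}. The second point can now be read from the definitions at $s=0$. The third point follows from the Lipschitz bounds of Lemmas~\ref{lem-rotation} and \ref{lem-release}.

Let $K\ge1$. By Lemma~\ref{lem-jk}, for large $k$ we have $\eta_{k+1}\le2e^{-k-\psi(K4^k)}$. The same lemma, applied with $4K$ at the index $k-1$, gives $\eta_k\le2e^{-(k-1)-\psi(K4^k)}$ for large $k$. This is the fourth point. The fifth is Lemma~\ref{lem-length}.\qed

\section{Proof of Theorem \ref{thm-counter}}\label{sec-proof}

\subsection{Regularity and periodic data}

\begin{lemma}
The map $A$ defined by \eqref{eq-def-A} is $\omega$-continuous.
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ be a Lipschitz constant for $f^m$ and $f^{-m}$. Let $B$ be a block of generation $k$ and length $\ell$, so that $\ell\le11c_14^k$. For $0\le i<\ell$, formula \eqref{eq-sB} shows that $s_B\circ f^{-mi}$ has Lipschitz constant at most $\ell(\ell+1)\epsilon^{-1}\Lambda^\ell$. Hence $T_B$ has Lipschitz constant at most
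$$\kappa_k\,\ell^2(\ell+1)\epsilon^{-1}\Lambda^\ell\le\kappa_k\,e^{K4^k/2},$$
for some $K\ge1$ which does not depend on $B$.

Let $\dist(x,y)=e^{-t}$ with $t\ge0$. If $K4^k\le t$, the Lipschitz bound gives $\|T_B(x)-T_B(y)\|\le\kappa_ke^{-t/2}$. If $K4^k>t$, then \eqref{eq-sup} and the fourth point of Proposition~\ref{prop-paths} give
$$\|T_B(x)-T_B(y)\|\le2\kappa_k\le2C_K\,e^{-k}e^{-\psi(t)} .$$
Summing over the blocks, we get $\|A(x)-A(y)\|=O(e^{-t/2}+e^{-\psi(t)})$. Since $\psi(t)=o(t)$, this is $O(\omega(e^{-t}))$. Distances larger than $1$ cause no difficulty, since $A$ is bounded.
\end{proof}

\begin{lemma}
If $f^np=p$ with $n\ge1$, then $A_n(p)=I$.
\end{lemma}

\begin{proof}
If $(B,t)$ is active for $p$, so is $(B,t+n)$. Neither is a descendant of the other, so their spans are disjoint by Lemma~\ref{lem-nested}. Thus the active pairs have bounded length, and each of them is maximal or descends from a maximal one. The spans of the maximal pairs are disjoint, and they form a family invariant under translation by $n$.

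By Lemma~\ref{lem-telescope}, $A(f^tp)=I$ if $t$ lies in none of these spans. Along the span of a maximal pair $(B,t)$ of weight $s$, the matrices are the entries of $\Phi_B(s)$, separated by identity matrices. Their product is $I$ by Proposition~\ref{prop-paths}.

If $p$ has no accident, we are done. Otherwise let $t$ be an accident. Then $t+n$ is also one, so no maximal span straddles an end of $[t,t+n)$. Hence $A_n(f^tp)=I$, and $A_n(p)$ is conjugate to this matrix.
\end{proof}

\subsection{Last step in the proof of Theorem \ref{thm-counter}}

For each $k$, identify $W_k^+$ with the first child of $W_{k+1}^+$ which is a copy of it. These nested words grow on both sides, so they define a sequence $\xi\in\CA^\Z$. Let $z$ be a point given by (H3) for $\xi$. Each of the nested words yields an active pair for $z$, and every time belongs to infinitely many of their spans. By Lemma~\ref{lem-telescope}, $A(f^{mi}z)=E(\xi_i)$ for all $i$, and $A=I$ at the other points of the orbit of $z$.

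On the closure $Z$ of this orbit we thus have $A=\diag(e^\varphi,e^{-\varphi})$, with $\varphi$ continuous. The occurrence of $W_k^+$ gives an orbit segment of length $m\ell_k\le mc_14^k$ on which the Birkhoff sum of $\varphi$ is $4^k\log2$. Any limit of the empirical measures of these segments is an invariant measure on $Z$, for which the integral of $\varphi$ is at least $\log2/(mc_1)$. Some ergodic component $\mu$ satisfies $\int\varphi\,d\mu>0$. This integral is the top Lyapunov exponent of $\mu$. In particular the cocycle is not bounded, so it is not a coboundary.\qed

\begin{remark}
The proof uses only (H3) and the fact that $f$ is a bi-Lipschitz homeomorphism of a compact metric space. So Theorem~\ref{thm-counter} also holds on the whole manifold, for every $C^1$ diffeomorphism of a compact manifold with a transverse homoclinic point.
\end{remark}

\section{The case of one-sided shifts}

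Our cocycle looks at both the past and the future of an orbit. This cannot be avoided. The next proposition is elementary and may be known.

\begin{proposition}\label{prop-onesided}
Let $\sigma$ be a one-sided full shift on at least two symbols, and let $\omega$ be a Dini modulus. Every $\omega$-continuous cocycle over $\sigma$, with values in the invertible elements of a Banach algebra and with trivial periodic data, is a coboundary.
\end{proposition}

\begin{proof}
Let $0$ be a symbol. We have $A(0^\infty)=I$. Hence there is a summable sequence $(v_i)$ such that $\|A(x)^{\pm1}-I\|\le v_i$ whenever $x$ begins with $0^i$. Put $M=\prod_{i\ge1}(1+v_i)$.

Let $u$ be a finite word and $p=(u0^j)^\infty$. The product $A_{|u|}(p)$ is the inverse of $A_j(\sigma^{|u|}p)$, so $\|A_{|u|}(p)^{\pm1}\|\le M$. Letting $j\to\infty$, we get $\|A_{|u|}(u0^\infty)^{\pm1}\|\le M$. For any two words $u$ and $w$,
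$$A_{|u|}(uw0^\infty)=A_{|w|}(w0^\infty)^{-1}A_{|uw|}(uw0^\infty).$$
By density, $\|A_n(x)^{\pm1}\|\le M^2$ for all $n$ and $x$. We conclude with Lemma~\ref{lem-extend} below. Its proof uses only (H2) and a dense forward orbit, and both are available here.
\end{proof}

By Sinai's lemma, a H\"older function on a two-sided shift is cohomologous to a function of the future coordinates. Take $\omega(r)=\exp(-|\log r|^{1/2})$ near $0$, and let $X$ be a two-sided full shift. By Proposition~\ref{prop-onesided}, the cocycle of Theorem~\ref{thm-counter} is not continuously cohomologous to any Dini cocycle depending only on the future.

\section{Appendix: Proof of Theorem \ref{thm-livsic}}

Since $X$ is compact, $x\mapsto A(x)^{-1}$ is bounded, hence $\omega$-continuous too. Let $H>0$ be a constant of $\omega$-continuity for both maps, and put $H'=2H/\gamma$. We study the non-decreasing sequence
$$b(N)=\sup\big\{\|A_i(x)^{\pm1}\|:\ x\in X,\ 0\le i\le N\big\}.$$
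It satisfies $b(0)=1$ and $b(N)\le b(1)^N$. For $N\ge1$ we write
$$b^*(N)=\max_{i+j=N-1}b(i)b(j).$$

\subsection{A recursive inequality}

\begin{lemma}\label{lem-compare}
If $\dist(f^jx,f^jp)\le re^{-\gamma\min(j,N-j)}$ for $0\le j<N$, then
$$\|A_N(x)^{\pm1}-A_N(p)^{\pm1}\|\le H'\,\wt\omega(e^\gamma r)\,b^*(N).$$
\end{lemma}

\begin{proof}
We have the two telescoping identities
\begin{align*}
A_N(x)-A_N(p)&=\sum_{j=0}^{N-1}A_{N-1-j}(f^{j+1}x)\big[A(f^jx)-A(f^jp)\big]A_j(p),\\
A_N(x)^{-1}-A_N(p)^{-1}&=\sum_{j=0}^{N-1}A_j(p)^{-1}\big[A(f^jx)^{-1}-A(f^jp)^{-1}\big]A_{N-1-j}(f^{j+1}x)^{-1}.
\end{align*}
Each sum has norm at most $2Hb^*(N)\sum_{i\ge0}\omega(re^{-\gamma i})$. As $\omega$ is non-decreasing, $\sum_{i\ge0}\omega(re^{-\gamma i})\le\gamma^{-1}\wt\omega(e^\gamma r)$.
\end{proof}

Put $\tau(n)=H'\wt\omega(C_0e^{\gamma-\gamma n})$. This sequence decreases to $0$. By monotonicity and an affine change of variable, the hypothesis $J(\wt\omega)=\infty$ gives
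\begin{equation}\label{eq-div}
\sum_{n\ge1}\frac{\log(1/\tau(n))}{n(n+1)}=+\infty .
\end{equation}

\begin{lemma}\label{lem-recursion}
Let $M\ge1$, and assume that $\|A_q(p)^{\pm1}\|\le M$ whenever $f^qp=p$. Then for all $n,N\ge1$,
\begin{equation}\label{eq-rec}
b(N)\le M\,b(2n+c)+\tau(n)\,b^*(N).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in X$. Apply (H1) to the point $f^{-n}x$ and the length $N+2n$, and move the resulting periodic point forward by $n$ steps. We obtain $p=f^qp$, with $N\le q\le N+2n+c$, such that
$$\dist(f^jx,f^jp)\le C_0e^{-\gamma n}e^{-\gamma\min(j,N-j)}\qquad(0\le j\le N).$$
From $A_q(p)=A_{q-N}(f^Np)A_N(p)$ we get $\|A_N(p)^{\pm1}\|\le Mb(2n+c)$. By Lemma~\ref{lem-compare}, $\|A_N(x)^{\pm1}\|$ is at most the right-hand side of \eqref{eq-rec}. That side is at least $1$ and is non-decreasing in $N$, so it also bounds $b(N)$.
\end{proof}

\subsection{Sum over the scales}

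\begin{lemma}\label{lem-bounded}
Conditions \eqref{eq-div} and \eqref{eq-rec} imply that $b$ is bounded.
\end{lemma}

\begin{proof}
Assume that $b$ is unbounded. For each integer $t\ge1$, let $n_t$ be the least $n\ge1$ with
$$\tau(n)\le\frac{1}{4Me^{t+1}},$$
and put $m_t=2n_t+c$. The sequence $(m_t)$ is non-decreasing.

\emph{Step 1: we have $b(m_t)>e^{t+1}$ for all $t$.} Suppose not, and put $\beta=Me^{t+1}$. If $b(i)\le2\beta$ for all $i<N$, then \eqref{eq-rec} with $n=n_t$ gives
$$b(N)\le\beta+\frac1{4\beta}(2\beta)^2=2\beta .$$
By induction $b$ is bounded, which is a contradiction.

\emph{Step 2: the series $\sum_t1/m_t$ converges.} Fix $t_1\ge1$ and put $N_0=m_{t_1}$. For $0\le t\le t_1$, define
$$\lambda_t=\max_{1\le N\le N_0}\frac{\log b(N)-t}{N}.$$
Then $b(N)\le e^{t+\lambda_tN}$ for $0\le N\le N_0$, and $\lambda_0\le\log b(1)$. Let $1\le t\le t_1$. Step 1 gives $\lambda_t>1/m_t$. Let $N$ realize the maximum defining $\lambda_t$. Inequality \eqref{eq-rec} with $n=n_t$ yields
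$$e^{t+\lambda_tN}=b(N)\le Me^{t+\lambda_tm_t}+\tau(n_t)e^{2t+\lambda_tN}\le Me^{t+\lambda_tm_t}+\tfrac12e^{t+\lambda_tN}.$$
Hence $\lambda_t(N-m_t)\le\log(2M)$, and therefore $N\le(1+\log(2M))\,m_t$. Using the same $N$ in the definition of $\lambda_{t-1}$, we find
$$\lambda_{t-1}\ge\lambda_t+\frac1N\ge\lambda_t+\frac1{(1+\log(2M))\,m_t}.$$
These inequalities telescope. Since $\lambda_{t_1}>0$, we get
$$\sum_{t=1}^{t_1}\frac1{m_t}\le(1+\log(2M))\log b(1),$$
and this bound does not depend on $t_1$.

\emph{Step 3: the same series diverges.} Since $1/n_t=\sum_{n\ge n_t}\frac1{n(n+1)}$, we have
$$\sum_{t\ge1}\frac1{n_t}=\sum_{n\ge1}\frac{\#\{t\ge1:\ n_t\le n\}}{n(n+1)}\ge\sum_{n\ge1}\frac{\log(1/\tau(n))-\log(4M)-2}{n(n+1)} .$$
The last series diverges by \eqref{eq-div}. As $m_t\le(2+c)n_t$, this contradicts Step 2.
\end{proof}

Lemmas~\ref{lem-recursion} and \ref{lem-bounded} prove the first point of Theorem~\ref{thm-livsic}.

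\subsection{Last part of the proof}

What remains is the classical argument of Liv\v{s}ic.

\begin{lemma}\label{lem-extend}
If $\omega$ is Dini, a bounded $\omega$-continuous cocycle with trivial periodic data is a coboundary.
\end{lemma}

\begin{proof}
Let $\bar b=\sup_Nb(N)$, and let $z$ have a dense forward orbit. This orbit is not eventually periodic, as $X$ is infinite. So we may define $P(f^nz)=A_n(z)$ for $n\ge0$, and we have $\|P^{\pm1}\|\le\bar b$.

Let $x=f^nz$ and $y=f^Nx$, with $N\ge1$ and $r=\dist(x,y)\le\delta_0$. The periodic point $p$ given by (H2) satisfies $A_N(p)=I$. By Lemma~\ref{lem-compare},
$$\|P(y)-P(x)\|=\|(A_N(x)-I)P(x)\|\le H'\,\bar b^{\,3}\,\wt\omega(e^\gamma C_0r).$$
Moreover $\|P(y)^{-1}-P(x)^{-1}\|\le\bar b^{\,2}\|P(y)-P(x)\|$. Thus $P$ and $P^{-1}$ are uniformly continuous on a dense set. Their continuous extensions to $X$ are inverse to each other. The identity $A(x)=P(fx)P(x)^{-1}$ holds on the forward orbit of $z$, hence everywhere.
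\end{proof}

If the periodic data are trivial, the first point of Theorem~\ref{thm-livsic} applies with $M=1$, and Lemma~\ref{lem-extend} gives the second point.\qed

\end{document}
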